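\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title[Sign uncertainty principles and polynomials of any degree]{Sign uncertainty principles\\ and polynomials of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B10; Secondary 31A15, 33E05, 52C17.}

\begin{document}

\begin{abstract}
We determine the high-dimensional asymptotics of the Bourgain--Clozel--Kahane and Cohn--Gon\c{c}alves sign uncertainty principles for polynomials times a Gaussian, for every rate of growth of the degree. For degree $n$ in dimension $d$, the optimal radius is asymptotic to $\sqrt{\Phi(n/d)\,d}/\pi$, where $\Phi$ is given by complete elliptic integrals. We also find the second term, uniformly as $\min(n,d)\to\infty$. In particular, polynomials attain the unrestricted asymptotics if and only if $n/d\to\infty$, which proves a conjecture of Cohn, Dong, and Gon\c{c}alves.
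\end{abstract}

\maketitle

\section{Introduction}

For an integrable function $f\colon\R^d\to\R$, write
\[
\widehat f(y)=\int_{\R^d}f(x)e^{-2\pi i\langle x,y\rangle}\,dx.
\]
How early can both $f$ and $\widehat f$ stop changing sign? Bourgain, Clozel, and Kahane \cite{BCK10} showed that if both are nonpositive at the origin and nonnegative outside a ball, and $f$ is not zero, then the radius of the ball is at least a constant times $\sqrt d$. Cohn and Gon\c{c}alves \cite{CG19} found a companion principle, with the signs of $\widehat f$ reversed, that is tied to the linear programming bound for sphere packing. The two principles reduce to the cases $s=1$ and $s=-1$ of the following problem.

\begin{problem}\label{problem}
Given $d\ge1$ and $s\in\{\pm1\}$, minimize $\rho$ over all nonzero, radial, integrable functions $f\colon\R^d\to\R$ such that $\widehat f=sf$, $f(0)=0$, and $f(x)\ge0$ for $|x|\ge\rho$.
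\end{problem}

For both signs the minimum is $(1/\pi+o(1))\sqrt d$ as $d\to\infty$. This was conjectured in \cite{ACHLT} and recently proved by OpenAI \cite[Chapter~1, Theorem~1.2]{OAI}.

Numerical work on Problem~\ref{problem} mostly uses functions $f(x)=p(2\pi|x|^2)e^{-\pi|x|^2}$ with $p$ a polynomial. So does work on the spinless modular bootstrap for free bosons, which is the case $s=-1$ \cite{HMR,ACHLT}. Let $\rho_{d,s,n}$ be the infimum of $\rho$ over such functions with $\deg p\le n$. Cohn, Dong, and Gon\c{c}alves \cite[Theorem~1.2]{CDG} proved that
\begin{equation}\label{eq:CDG}
\rho_{d,s,n}\sim\sqrt{\frac d{2\pi}}\qquad\text{if } d\to\infty \text{ and } 3\le n=o(d).
\end{equation}
For $n\sim cd$, they obtained the lower bound $\pi\bigl(c+1/2-\sqrt{c(c+1)}\bigr)-o(1)$ for $\pi^2\rho_{d,s,n}^2/d$, while \cite{OAI} gives the lower bound $1-o(1)$. They asked how the optimum depends on the degree, and they conjectured that no finite $c$ achieves the unrestricted asymptotics.

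Our main theorem gives the asymptotics for all degrees. Let
\[
K=\int_0^{\pi/2}\frac{d\theta}{\sqrt{1-\kappa^2\sin^2\theta}}\qquad\text{and}\qquad E=\int_0^{\pi/2}\sqrt{1-\kappa^2\sin^2\theta}\,d\theta
\]
be the complete elliptic integrals of modulus $\kappa$. For $c>0$, define $\kappa\in(0,1)$ and $\Phi(c)$ by
\[
K=\pi\Bigl(c+\frac12\Bigr)\qquad\text{and}\qquad\Phi(c)=K-\frac{K-E}{\kappa}.
\]

\begin{theorem}\label{theorem:intro}
For each $s=\pm1$,
\[
\rho_{d,s,n}\sim\frac{\sqrt{\Phi(n/d)\,d}}{\pi}
\]
as $d\to\infty$, uniformly over all integers $n\ge3$.
\end{theorem}

The function $\Phi$ decreases strictly from $\pi/2$ to $1$, with
\begin{equation}\label{eq:Phiasymp}
\Phi(c)=
\begin{cases}
\frac\pi2\bigl(1-\sqrt{2c}+O(c)\bigr)&\text{as }c\to0,\\[2pt]
1+(4+o(1))e^{-\pi(2c+1)}&\text{as }c\to\infty.
\end{cases}
\end{equation}
Thus no linear degree is asymptotically optimal, but the loss decays exponentially in $c$. For example, $\Phi(1)\approx1.0003$.

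We obtain Theorem~\ref{theorem:intro} from a two-term expansion. Let $a_1<a_2<\cdots$ be the zeros of $\Ai(-X)$, where $\Ai$ is the Airy function, so that $a_1=2.3381\ldots$. Set
\[
\Psi(c)=\left(\frac{4\pi^2}{3\kappa^2}\Bigl((2-\kappa^2)\Phi(c)-2(1-\kappa)^2K\Bigr)\right)^{1/3}.
\]

\begin{theorem}\label{theorem:main}
For each $s=\pm1$,
\[
\pi^2\rho_{d,s,n}^2=\Phi(n/d)\,d+(a_1+o(1))\,\Psi(n/d)\,d^{1/3}
\]
as $\min(n,d)\to\infty$, with no relation assumed between $n$ and $d$.
\end{theorem}

The next corollary contains the conjecture from \cite{CDG} and its converse.

\begin{corollary}\label{corollary}
Let $n=n(d)\ge3$ and $d\to\infty$. Then $\rho_{d,s,n}\sim\sqrt d/\pi$ if and only if $n/d\to\infty$. Furthermore, $\rho_{d,s,n}-\sqrt d/\pi\to0$ if and only if $n/d-(\log d)/(4\pi)\to+\infty$.
\end{corollary}

Our approach owes its starting point to \cite{OAI}, where the Mellin transform of $f$ is bounded by a harmonic majorant in a strip and positivity is proved by the saddle point method (see also \cite{Ed}). When the degree is constrained, the strip must be replaced by the complement of two parallel segments. This leads to an equilibrium problem in an external field, which we solve explicitly. Bounding polynomials by an equilibrium potential and discretizing the equilibrium measure are standard techniques in weighted approximation \cite{ST}. The second term comes from a quadrature formula at the Airy zeros, which plays the role that Gauss quadrature plays in \cite{CDG}. Formulas of this type were studied by Levin and Lubinsky \cite{LL}, and we prove the version we need.

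\section{Proof of Theorem~\ref{theorem:intro}}

Throughout the paper, $c=n/d$. The constants denoted by $C$ or implicit in $O$, $\lesssim$, and $\asymp$ are absolute unless we say otherwise.

The formulas $dK/d\kappa=(E-(1-\kappa^2)K)/(\kappa(1-\kappa^2))$ and $dE/d\kappa=(E-K)/\kappa$ give $d\Phi/d\kappa=(1-1/\kappa)\,dK/d\kappa$. In other words,
\begin{equation}\label{eq:Phiprime}
\Phi'(c)=-\pi\,\frac{1-\kappa}{\kappa}.
\end{equation}
The expansions of $K$ at $0$ and $1$ show that $\kappa^2=8c+O(c^2)$ as $c\to0$ and $1-\kappa\sim8e^{-\pi(2c+1)}$ as $c\to\infty$. The limits of $\Phi$ at these two ends are $\pi/2$ and $1$, and integrating \eqref{eq:Phiprime} gives \eqref{eq:Phiasymp}. The same expansions show that $\kappa\Psi^3$ tends to $2\pi^3$ and $4\pi^2/3$, respectively, and we will see in the proof of Lemma~\ref{lemma:potential} that $\Psi>0$. Hence
\begin{equation}\label{eq:sizes}
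\kappa^2\asymp\min(c,1),\qquad\Phi\asymp1,\qquad\Psi\asymp\kappa^{-1/3}.
\end{equation}

To deduce Theorem~\ref{theorem:intro} from Theorem~\ref{theorem:main}, it suffices to consider sequences along which $n$ is bounded or tends to infinity. The first case is \eqref{eq:CDG}. In the second, $\Psi d^{1/3}=O(\sqrt d)$ by \eqref{eq:sizes}, and Theorem~\ref{theorem:main} applies.

The first assertion of Corollary~\ref{corollary} follows because $\Phi$ decreases strictly to $1$. For the second, we may then assume $c\to\infty$, in which case Theorem~\ref{theorem:main} and \eqref{eq:Phiasymp} give
\[
\pi\rho_{d,s,n}-\sqrt d=(2+o(1))e^{-\pi(2c+1)}\sqrt d+O(d^{-1/6}).
\]
It remains to prove Theorem~\ref{theorem:main}.

\section{Proof of Theorem~\ref{theorem:main}}

\subsection{The Mellin transform}

Let $N=d/4$. Given $f(x)=p(2\pi|x|^2)e^{-\pi|x|^2}$, put
\[
g(t)=\frac{u^{2N}p(2u)e^{-u}}{\Gamma(2N)},\qquad\text{where }u=2Ne^t.
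\]
For $\re z>-1$,
\begin{equation}\label{eq:mellin}
\int_\R g(t)e^{N(z-1)t}\,dt=\gamma(z)P(z),\qquad\text{where }\gamma(z)=\frac{\Gamma(N(1+z))}{\Gamma(2N)\,(2N)^{N(z-1)}}
\end{equation}
and $P$ is a polynomial. The map $p\mapsto P$ is a linear bijection on real polynomials that preserves degrees, and $P(1)=\int g=\widehat f(0)$.

The Fourier transform replaces $P(z)$ with $P(-z)$. Indeed, for the Gaussian $e^{-au}$ with $u=\pi|x|^2$, the factor $P(z)$ in \eqref{eq:mellin} becomes $a^{-N(1+z)}$, while for its Fourier transform $a^{-2N}e^{-u/a}$ it becomes $a^{-N(1-z)}$. Differentiating repeatedly at $a=1$ proves the claim. We therefore call $P$, or the corresponding $g$, \emph{admissible} if $P$ is real and nonzero, $\deg P\le n$, $P(-z)=sP(z)$, and $P(1)=0$.

From now on $x$ and $y$ denote the real and imaginary parts of $z$. For $x\ge0$, Stirling's formula gives
\begin{equation}\label{eq:stirling}
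|\gamma(z)|\asymp|1+z|^{-1/2}e^{N\re\Theta(z)},\qquad\text{where }\Theta(z)=(1+z)\log\frac{1+z}2-z+1,
\end{equation}
as well as $\gamma'/\gamma=N\Theta'+O(1/|1+z|)$.

Define
\[
t_0=\log\frac{2\Phi}\pi,\qquad\alpha=\Bigl(\frac{\Psi}{4\Phi}\Bigr)^3,\qquad\delta=(4\alpha N)^{-1/3},\qquad\ell=\frac1{N\delta}=\frac{\Psi}{\Phi\,d^{2/3}}.
\]
Our large parameter is $\Lambda=N\kappa^2\asymp\min(n,d)$. By \eqref{eq:sizes}, we have $\alpha\asymp1/\kappa$, $\delta\asymp\kappa\Lambda^{-1/3}$, and $\ell\asymp\kappa\Lambda^{-2/3}$. We will use the rescaled variables $X$ and $\zeta$ given by
\[
t=t_0+\ell X\qquad\text{and}\qquad z=1-\delta\zeta.
\]
A fixed value of $X$ corresponds to the radius $\rho$ with
\[
\pi^2\rho^2=\Phi de^{\ell X}=\Phi d+(X+o(1))\Psi d^{1/3}.
\]
Thus our task is to show that the best possible position for the last sign change of an admissible $g$ is $X=a_1+o(1)$.

\subsection{The equilibrium potential}

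The following lemma describes the limiting distribution of the zeros of a nearly optimal $P$. They lie on the two segments $\Sigma=\{\pm1+iy:|y|\le b\}$.

\begin{lemma}\label{lemma:potential}
There is an absolute constant $r\in(0,1/4]$ with the following property. For each $c>0$, there are $b>0$ and a continuous, even function $\nu\ge0$ on $[-b,b]$, decreasing on $[0,b]$ and with integral $2c$, such that the functions
\[
U(z)=\int_{-b}^b\log\bigl|(z-1-i\tau)(z+1-i\tau)\bigr|\,\nu(\tau)\,d\tau+\mathrm{constant},
\]
normalized by $U(1)=0$, and $V=U+\re\Theta$ and $A=-\partial V/\partial y$, defined for $x>-1$, satisfy these conditions:
\begin{enumerate}
\item $V(1+iy)=0$ for $|y|\le b$, and $A(x+iy)\ge0$ for $y\ge0$.
\item $r\kappa\le b\lesssim\kappa(1+c)^2$ and $\kappa\lesssim\nu(r\kappa)\le\nu(0)\lesssim\kappa(1+c)$.
\item For $|\xi|\le r\kappa$,
\[
V(1-\xi)=\re\bigl(-t_0\xi+\alpha\xi^3/3\bigr)+V_1(\xi)+V_2(\xi),
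\]
where $|V_1(\xi)|\le C\,|\re\xi|\,|\xi|^4/\kappa^3\le\alpha\,|\re\xi|\,|\xi|^2/6$, while $V_2(\xi)=0$ for $\re\xi\ge0$ and $V_2(\xi)\gtrsim\kappa\,|\re\xi|$ for $\re\xi<0$.
\item $A(x+iy)\gtrsim\min(c,1-x)/y$ for $0\le x\le1$ and $y\ge C\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=(1-\kappa)/(1+\kappa)$, and let $K_1$ and $E_1$ be the complete elliptic integrals of modulus $\sqrt{1-k^2}$. Landen's transformation \cite[\S19.8]{DLMF} says that $(1+k)K_1=2K$ and $E_1=(1+k)E-kK_1$, and so
\[
D:=E_1-k^2K_1=(1-k)\Phi.
\]
For $w$ in the upper half-plane, set
\[
z(w)=\frac2\pi\int_0^w\frac{E_1-k^2K_1v^2}{\sqrt{(1-v^2)(1-k^2v^2)}}\,dv,\qquad H(w)=\sqrt{\frac{(1+w)(1+kw)}{(1-w)(1-kw)}},
\]
with square roots equal to $1$ at the origin.

Legendre's relation gives $z(1)=1$. On $(1,1/k)$, the substitution $k^2v^2=\Delta^2:=\cos^2\theta+k^2\sin^2\theta$ turns $dz$ into $(2i/\pi)(E_1-K_1\Delta^2)\,|d\theta|/\Delta$, whose integral is zero. Thus $z$ climbs from $1$ to $1+ib$ and returns, where
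\[
b=\frac1\pi\int_0^{\pi/2}|E_1-K_1\Delta^2|\,\frac{d\theta}\Delta.
\]
It follows that $z(w)$ is a Schwarz--Christoffel map onto $\Omega=\{y>0\}\setminus\Sigma$, with $z=2kK_1w/\pi+O(1/w)$ at infinity. Since $E_1/K_1$ is a mean of $\Delta^2\in[k^2,1]$ and $1-k^2\asymp\kappa$, we have $\kappa\lesssim b\lesssim\kappa K_1^2\lesssim\kappa(1+c)^2$.

Consider the function $W=(1-z)H/2$ on $\Omega$. Its argument is bounded and harmonic. The boundary values are $0$ for $w>-1$, which includes both sides of the right segment, $\pi/2-\arctan(y/2)$ on the left segment, and $\pi$ for $z<-1$. Hence $\arg W>0$ in $\Omega$. Furthermore, $W$ is finite and nonzero at $w=1$ and $w=1/k$. Thus $\log W$ extends across $(-1,\infty)$ as a holomorphic function of $w$, and it increases along this interval.

Now let
\[
F=\log W-\log\frac{1+z}2=\log\Bigl(H\,\frac{1-z}{1+z}\Bigr).
\]
This function is bounded on $\Omega$ and real on the real axis. Its imaginary part is $-\arctan(y/2)$ on both sides of both segments, so $\im F\le0$ on $\Omega$. By reflection, $F$ extends to an odd holomorphic function on $\C\setminus\Sigma$, and at infinity
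\[
F\sim\frac{1+1/k}w-\frac2z\sim\frac{4K/\pi-2}z=\frac{4c}z.
\]
Define $\nu(y)$ by letting $2\pi\nu(y)$ be the jump of $F$ across $1+iy$ from left to right. It is real, and the monotonicity of $\log W$ shows that it is nonnegative and decreasing in $|y|$. Cauchy's formula gives
\[
F(z)=\int_{-b}^b\Bigl(\frac1{z-1-i\tau}+\frac1{z+1-i\tau}\Bigr)\nu(\tau)\,d\tau.
\]
Therefore $\int\nu=2c$ and $\partial_xV-i\partial_yV=F+\Theta'=\log W$. In particular $A=\arg W$, which proves (1).

Next, write $z=1-\xi$. Since $\log W$ is real on the real axis and on the right segment, its restrictions to $x<1$ and to $x>1$ extend by reflection to even holomorphic functions $\omega_-(\xi)$ and $\omega_+(\xi)$ on $|\xi|<\min(b,1)$. Their imaginary parts are $O(|\xi|)$, because $0\le A\le\arg(1+z)$ on $\Omega$. Cauchy's estimates show that on a disk whose radius is a small constant times $\kappa$,
\[
\omega_\pm(\xi)=\omega_\pm(0)+\tfrac12\omega_\pm''(0)\xi^2+O(|\xi|^4/\kappa^3)\qquad\text{with }\omega_\pm''(0)=O(1/\kappa).
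\]
To find the coefficients of $\omega_-$, put $w=1-h$. Then
\begin{align*}
\xi&=\frac{2D}\pi\sqrt{\frac{2h}{1-k^2}}\left(1+\frac h3\Bigl(\frac{2k^2K_1}D+\frac14-\frac{k^2}{1-k^2}\Bigr)+O_k(h^2)\right),\\
H&=\sqrt{\frac{2(1+k)}{h(1-k)}}\left(1-h\Bigl(\frac14+\frac k{1-k^2}\Bigr)+O_k(h^2)\right).
\end{align*}
Multiplying these expansions gives $\omega_-(0)=\log(2\Phi/\pi)=t_0$ and
\begin{align*}
-\tfrac12\omega_-''(0)&=\frac{\pi^2}{48D^2}\Bigl(1+6k+k^2-\frac{4k^2(1-k^2)K_1}D\Bigr)\\
&=\frac{\pi^2\bigl((2-\kappa^2)\Phi-2(1-\kappa)^2K\bigr)}{48\kappa^2\Phi^3}=\alpha.
\end{align*}
Because $\im\omega_->0$ on a full quadrant at $\xi=0$, the quadratic term cannot vanish, and $\alpha>0$. This completes the proof of \eqref{eq:sizes}, so $\alpha\asymp1/\kappa$.

For a small enough absolute constant $r_1$, monotonicity of $\log W$ now gives
\[
2\pi\nu(r_1\kappa)\ge\omega_-(2ir_1\kappa)-\omega_-(ir_1\kappa)\gtrsim\kappa.
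\]
Also $\omega_+(\xi)-\omega_-(\xi)=2\pi\nu(0)+O(|\xi|^2/\kappa)$, whence $\nu(0)\le\nu(r_1\kappa)+O(\kappa)\lesssim c/\kappa+\kappa\lesssim\kappa(1+c)$. If $r<r_1$ is small enough, then $\re(\omega_+-\omega_-)\gtrsim\kappa$ for $|\xi|\le r\kappa$. This proves (2), and (3) follows by integrating $\partial_xV=\re\omega_\pm$ horizontally from the segment, where $V=0$.

Finally, for $y\ge2b$ we have $|F|\le8c/y$, and so
\begin{equation}\label{eq:far}
A(x+iy)\ge\arctan\frac y{1+x}-\frac{8c}y.
\end{equation}
When $c\le1$, we have $b\asymp\kappa\asymp\sqrt c$, and \eqref{eq:far} implies (4). When $c\ge1$, we use instead that $U$ is even in $x$, which gives
\[
\arg W(-1+iy)=\pi/2-\arctan(y/2)+A(1+iy)\ge\arctan(2/y).
\]
For $y\ge1$, the left side of the square $[-1,1]\times[y-1,y+1]$ has harmonic measure $\gtrsim1-x$ at $x+iy$. Hence $A(x+iy)\gtrsim(1-x)/y$, as desired.
\end{proof}

\subsection{The limiting problem}

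Write $\cL G(\zeta)=\int_\R G(X)e^{-\zeta X}\,dX$. The next two lemmas solve the extremal problem that remains after rescaling. Constants in this subsection may depend on $G$ and $\eta$.

For each $\eta>0$, fix a smooth probability density $\chi$ supported in $[0,\eta]$ such that $|\cL\chi(\zeta)|\le Ce^{-2|\zeta|^{1/2}}$ for $\re\zeta\ge0$. For example, one can convolve the uniform distributions on $[0,\eta j^{-3/2}/3]$ for $j\ge1$.

We also recall the standard asymptotics of the Airy functions \cite[\S\S9.2 and~9.7]{DLMF}. Write $X=-q^2$ with $\re q\ge0$. Then for large $|X|$,
\begin{equation}\label{eq:airy}
\begin{aligned}
|\Ai(-X)|&\lesssim|X|^{-1/4}e^{-\frac23\re q^3},\\
|\Bi(-X)\pm i\Ai(-X)|&\lesssim|X|^{-1/4}e^{\frac23\re q^3}\qquad\text{if }\pm\im X\ge0.
\end{aligned}
\end{equation}
On the circles $\frac23|X|^{3/2}\in\pi/4+\pi\Z$, the first bound also holds with $\gtrsim$.

\begin{lemma}\label{lemma:airylower}
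Let $G\colon\R\to\R$ be continuous and not identically zero, with $G(X)e^{-\sigma X}$ integrable for all $\sigma\ge0$ and $|\cL G(\zeta)|\le Ce^{\re\zeta^3/12}$ for $\re\zeta>0$. If $\int G\le0$ and $G\ge0$ on $[X_0,\infty)$, then $X_0\ge a_1$.
\end{lemma}

\begin{proof}
Suppose $X_0+\eta<a_1$, and let $G_1=G*\chi$. The transforms of $G$ and $G_1$ have Gaussian decay on each line $\re\zeta=\sigma>0$, so Laplace inversion shows that both functions are entire. In particular, $G_1(a_j)>0$ for all $j$.

For $X=-q^2$ with $\re q>0$, we invert along the line $\zeta=2q+i\tau$, on which $\zeta^3/12+\zeta X=-\frac43q^3-\frac12q\tau^2-\frac i{12}\tau^3$. Splitting the integral at $|\tau|=|q|$ gives
\[
|G_1(X)|\le Ce^{-\frac43\re q^3}\bigl(e^{-|q|^{1/2}}+e^{-|q|^2\re q/2}\bigr).
\]
Now integrate $G_1(X)\Bi(-X)/\Ai(-X)$ around one of the circles $|X|=R$ mentioned after \eqref{eq:airy}. On the upper and lower semicircles, write
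\[
\frac\Bi\Ai=\frac{\Bi\pm i\Ai}\Ai\mp i,
\]
respectively. By \eqref{eq:airy}, the first term contributes $O(R^{-1/2})$, while the second contributes $2i\int_{-R}^RG_1$ in total. Since the Wronskian of $\Ai$ and $\Bi$ is $1/\pi$, the residue at $a_j$ is $G_1(a_j)/(\pi\Ai'(-a_j)^2)$. Letting $R\to\infty$ yields
\[
\int_\R G=\int_\R G_1=\sum_{j\ge1}\frac{G_1(a_j)}{\Ai'(-a_j)^2}>0,
\]
which is a contradiction.
\end{proof}

\begin{lemma}\label{lemma:airyupper}
For each $\eta>0$, there is a continuous function $G\colon\R\to\R$, with $G(X)e^{-\sigma X}$ integrable for all $\sigma\ge0$, such that $G\ge0$ on $[a_1+\eta,\infty)$,
\[
|\cL G(\zeta)|\le Ce^{\re\zeta^3/12-|\zeta|^{1/2}}\qquad\text{for }\re\zeta\ge0,
\]
and $\cL G(\sigma)\le-\sqrt\sigma/C$ for $0<\sigma\le1$.
\end{lemma}

\begin{proof}
We take $G=G_0*\chi$, where $G_0(X)=\Ai(-X)^2/(X-a_1)$. The entire function $\Ai(-X)(\Bi(-X)+i\Ai(-X))/(X-a_1)$ is $O(|X|^{-3/2})$ in the upper half-plane by \eqref{eq:airy}. Its integral over $\R$ therefore vanishes, and taking imaginary parts gives $\cL G_0(0)=0$. The identity
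\[
\int_\R\Ai(-X)^2e^{-\zeta X}\,dX=\frac{e^{\zeta^3/12}}{2\sqrt{\pi\zeta}}\qquad(\re\zeta>0),
\]
for which see \cite[Lemma~2.6]{Ok}, determines the derivative of $e^{a_1\zeta}\cL G_0(\zeta)$, and we get
\[
\cL G_0(\zeta)=-\int_0^\zeta\frac{e^{a_1(q-\zeta)+q^3/12}}{2\sqrt{\pi q}}\,dq.
\]
This gives the bound on $\cL G(\sigma)$. It also gives $|\cL G_0(\zeta)|\le C|\zeta|^{1/2}e^{\re\zeta^3/12}$ for $|\arg\zeta|\le\pi/6$, by integrating along a straight line.

For $\pi/6\le\arg\zeta\le\pi/2$, consider the integral of the same integrand along the ray $q=\zeta+ve^{i\pi/3}$ with $v\ge0$. On this ray, $\re q^3\le\re\zeta^3-v^3$ and $|q|\ge\max(v,|\zeta|)$. The integral is therefore $O(e^{\re\zeta^3/12})$, and it tends to zero as $\zeta\to i\infty$. It differs from $\cL G_0(\zeta)$ by a constant times $e^{-a_1\zeta}$, and the constant is zero by the Riemann--Lebesgue lemma. The remaining sector follows by conjugation, and multiplying by $\cL\chi$ completes the proof.
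\end{proof}

\subsection{The lower bound}

Fix $X_0$, and suppose that along a sequence with $\Lambda\to\infty$ there are admissible functions $g$ that are nonnegative for $t\ge t_0+\ell X_0$. We will show that $X_0\ge a_1$.

Normalize so that $\int|g|=1$. Then $|\gamma P|\le1$ on the line $x=1$. By \eqref{eq:stirling}, Lemma~\ref{lemma:potential}(1), and the parity of $P$, we have $|P|\le C(1+|y|)^{1/2}e^{NU}$ on $\Sigma$. Let $\mathcal G$ be the Green's function, with pole at infinity, of the complement of the segment $[1-ir\kappa,1+ir\kappa]\subseteq\Sigma$, so that $e^{\mathcal G(z)}\asymp1+|z-1|/\kappa$. The function $\log|P|-NU-\mathcal G$ is subharmonic off $\Sigma$ and at most $C$ on $\Sigma$. It tends to $-\infty$ at infinity, because $NU=n\log|z|+O_{n,d}(1)$ there. By the maximum principle,
\begin{equation}\label{eq:BW}
|\gamma(z)P(z)|\le C\bigl(1+|z-1|/\kappa\bigr)e^{NV(z)}\qquad\text{for }x\ge0.
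\end{equation}

Let $G_\Lambda(X)=\ell g(t_0+\ell X)$, so that $\cL G_\Lambda(\zeta)=e^{t_0\zeta/\ell}(\gamma P)(1-\delta\zeta)$. Since $N\alpha\delta^3=1/4$, inequality \eqref{eq:BW} and Lemma~\ref{lemma:potential}(3) give
\[
|\cL G_\Lambda(\zeta)|\le Ce^{\re\zeta^3/12+o(1)}
\]
locally uniformly in $\re\zeta>0$. By Montel's theorem, we may assume that $\cL G_\Lambda$ converges locally uniformly there.

We claim that it also converges in $L^1$ on each line $\zeta=\sigma+i\tau$ with $\sigma>0$. For $|\tau|\le r\kappa/(2\delta)$, Lemma~\ref{lemma:potential}(3) gives
\[
NV(1-\delta\zeta)+t_0\sigma/\ell\le\sigma^3-\sigma\tau^2/8.
\]
Beyond this range, $V$ decreases with $|y|$, and Lemma~\ref{lemma:potential}(4) gives $NA\ge3/y$ for $y\ge C\kappa$ once $\Lambda$ is large. The integral of $|\cL G_\Lambda|$ over $|\tau|\ge r\kappa/(2\delta)$ is therefore at most $C(\kappa/\delta)\exp(\sigma^3-\sigma\Lambda^{2/3}/C)$, which tends to zero. The claim follows by dominated convergence.

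By Laplace inversion, $G_\Lambda$ converges locally uniformly to a continuous function $G$, and $|G_\Lambda(X)|\le C_\sigma e^{\sigma X}$ for each $\sigma>0$ once $\Lambda$ is large. Hence $\cL G_\Lambda\to\cL G$ for $\re\zeta>0$, and $\int|G|\le1$ by Fatou's lemma. Because $\int G_\Lambda=0$, the negative part of $G_\Lambda$ has integral $1/2$. It is supported in $(-\infty,X_0]$ and bounded by $C_1e^X$, so the negative part of $G$ also has integral $1/2$. Thus $G\ne0$ and $\int G\le0$, and Lemma~\ref{lemma:airylower} gives $X_0\ge a_1$. This proves the lower bound in Theorem~\ref{theorem:main}.

\subsection{A positive eigenfunction}

For the upper bound, we may assume that $n$ is a multiple of $4$ and $n\le d^2$. Indeed, replacing $n$ with $4\lfloor\min(n,d^2)/4\rfloor$ cannot decrease $\rho_{d,s,n}$. It changes $\Psi$ by a factor of $1+o(1)$, and by \eqref{eq:Phiprime} and \eqref{eq:Phiasymp} it changes $\Phi d$ by $O(1/\kappa)$, which is negligible compared with $\Psi d^{1/3}\asymp\Lambda^{1/3}/\kappa$. We then have $\sqrt n\lesssim\Lambda\lesssim n$, and Lemma~\ref{lemma:potential}(2) gives $N\nu(0)\lesssim n/\kappa$ and $b\lesssim\kappa n^2$. From now on $\Lambda$ is sufficiently large.

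We first build an eigenfunction that is positive for $t\ge t_0$, by discretizing $\nu$ and omitting a few zeros near the real axis. Let $J=\lceil\log^2n\rceil$, and define $\varepsilon$ and $y_1<\dots<y_{n/4}$ by
\[
N\int_0^\varepsilon\nu=J\qquad\text{and}\qquad N\int_0^{y_j}\nu=j-\frac12.
\]
Then $\kappa/n\lesssim\varepsilon\lesssim\kappa J/\Lambda$ and $y_{j+1}-y_j\gtrsim\kappa/n$. Let $P_*$ be the multiple of
\[
z^{(1-s)/2}\prod_{J<j\le n/4}\bigl((z-1)^2+y_j^2\bigr)\bigl((z+1)^2+y_j^2\bigr)
\]
with $P_*(1)=1$. It satisfies $\deg P_*\le n$ and $P_*(-z)=sP_*(z)$. Let $L_*=\gamma P_*$, and let $g_*$ correspond to $P_*$ under \eqref{eq:mellin}. Define $U_*$, $V_*$, and $A_*$ in the same way as $U$, $V$, and $A$, but with $\nu$ restricted to $|\tau|\ge\varepsilon$.

Put $h=\kappa/n^2$. We claim that
\begin{equation}\label{eq:discrete}
\log|P_*(z)|\le\log|z|^{(1-s)/2}+NU_*(z)+O(\log n),
\end{equation}
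with equality if $z$ is at distance at least $h$ from the zeros of $P_*$. To see why, note that the counting function of the $y_j$ with $j>J$ differs from $N\int_\varepsilon^\tau\nu$ by at most $1/2$ on $[\varepsilon,b]$, and the two agree at the endpoints. The function $w\mapsto\log\max(|z-w|,h)$ has total variation $O(\log(b/h))=O(\log n)$ along $\Sigma$, and truncating the logarithm in this way changes $NU_*$ by $O(N\nu(0)h)=O(1)$. Integration by parts now proves the claim up to an additive constant, which is $O(\log n)$ by the case $z=1$.

The same truncation shows that $N(U-U_*)=O(J\log n)$ for $|z-1|\le r\kappa$. Therefore
\begin{equation}\label{eq:Lstar}
\log|L_*(z)|=NV(z)+O(\log^3n)
\end{equation}
if $|z-1|\le r\kappa$ and $z$ is at distance at least $h$ from the zeros of $P_*$.

\begin{lemma}\label{lemma:saddle}
For each $t\ge t_0$, there is an $x>1-r\kappa$ such that $L_*'(x)/L_*(x)=Nt$ and
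\[
g_*(t)\ge\frac{I}{2},\qquad\text{where }I=\frac N{2\pi}e^{-N(x-1)t}\int_\R|L_*(x+iy)|\,dy.
\]
\end{lemma}

\begin{proof}
The function $L_*(x)e^{-N(x-1)t}$ equals $1$ at $x=1$ and tends to infinity with $x$. At $x=1-r\kappa$ it is at least $\exp(\Lambda/C-C\log^3n)>1$, by \eqref{eq:Lstar} and Lemma~\ref{lemma:potential}(3). It therefore has a minimum at some $x>1-r\kappa$, where $S=\log L_*$ satisfies $S'(x)=Nt$. By inversion,
\[
g_*(t)=\frac N{2\pi}e^{-N(x-1)t}\int_\R L_*(x+iy)e^{-iNty}\,dy.
\]

Let $\lambda=|x-1+i\varepsilon|/4$ and $B=N\partial_yA_*(x)$. The omitted part of $\nu$ is a positive combination of indicator functions of intervals $[-\beta,\beta]$ with $\beta\le\varepsilon$. For real $v$,
\[
\frac\partial{\partial y}\int_{-\beta}^\beta\log|v+iy-i\tau|\,d\tau=\log\frac{|v+i(y+\beta)|}{|v+i(y-\beta)|}.
\]
This is nonnegative for $y\ge0$, and its derivative at $y=0$ is $2\beta/(v^2+\beta^2)$. Hence $A_*\ge A\ge0$ for $y\ge0$, and
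\begin{equation}\label{eq:B}
B\ge\frac{2J}{(x-1)^2+\varepsilon^2}=\frac J{8\lambda^2}
\end{equation}
(by continuity if $x=1$).

The disk $|z-x|\le2\lambda$ lies at distance at least $2\lambda$ from the imaginary axis and from the support of the measure defining $U_*$. On this disk, $V_*=\re\phi$ for a holomorphic function $\phi$ that is real on the real axis, and $\im\phi'=A_*$. The Taylor coefficients $\beta_j$ of $N\phi'$ at $x$ satisfy
\[
\beta_j(2\lambda)^j=\frac2\pi\int_0^\pi NA_*(x+2\lambda e^{i\theta})\sin(j\theta)\,d\theta\qquad(j\ge1).
\]
Since $\beta_1=B$ and $|\sin(j\theta)|\le j\sin\theta$, we get $|\beta_j|\le jB(2\lambda)^{1-j}$. Stirling's formula and the integration by parts used for \eqref{eq:discrete}, now applied to $1/(z-w)$, give $S'=N\phi'+O(1/\lambda)$ on the disk. Together with \eqref{eq:B}, these estimates show that for $|y|\le\lambda$,
\[
S(x+iy)-S(x)-iNty=-\frac{By^2}2\Bigl(1+O\Bigl(\frac{|y|}\lambda+\frac1J\Bigr)\Bigr).
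\]
Let $\lambda_1$ be a sufficiently small constant times $\lambda$. Because $B\lambda^2\to\infty$, the integrals of $L_*(x+iy)e^{-iNty}$ and of $|L_*(x+iy)|$ over $|y|\le\lambda_1$ are both $(1+o(1))\sqrt{2\pi/B}\,L_*(x)$, uniformly in $t$.

For $|y|\ge\lambda_1$, we use \eqref{eq:stirling} and \eqref{eq:discrete} to get
\[
|L_*(x+iy)|\le n^C(1+|y|/\lambda)\,e^{N(V_*(x+iy)-V_*(x))}L_*(x).
\]
The exponent is at most $-B\lambda^2/C$ at $|y|=\lambda_1$, by the bounds on $\beta_j$, and it decreases with $|y|$. Since $\lambda\gtrsim\kappa x/n$, inequality \eqref{eq:far} gives $NA_*\ge3/y$ for $y\ge n^5\lambda$. The integral over $|y|\ge\lambda_1$ is thus at most $n^C\lambda e^{-B\lambda^2/C}L_*(x)$. This is $o(B^{-1/2}L_*(x))$, because $B\lambda^2\ge(\log^2n)/8$, and the lemma follows.
\end{proof}

\subsection{The upper bound}

Fix $\eta>0$, on which constants may now depend, and take $G$ from Lemma~\ref{lemma:airyupper}. We will approximate $G$ by interpolating its transform at the zeros of $P_*$, and then use $g_*$ to absorb the error.

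Let $\sigma_0=\Lambda^{-1/2}$ and $R=\Lambda^{1/10}$. The function $g_0(t)=\ell^{-1}G(X)e^{-2\sigma_0X}$ is nonnegative for $X\ge a_1+\eta$, and its transform is
\[
T(z)=\int_\R g_0(t)e^{N(z-1)t}\,dt=e^{-t_0\zeta/\ell}\cL G(\zeta+2\sigma_0)\qquad(\re\zeta>-2\sigma_0).
\]
In particular, $T(1)\le-\Lambda^{-1/4}/C$. Write $M(\zeta)=\re(-t_0\zeta/\ell+\zeta^3/12)$. For $|\zeta|\le2R$ with $\re\zeta>-2\sigma_0$, we have $\sigma_0|\zeta|^2=O(1)$ and $|\zeta|^5\Lambda^{-2/3}=O(1)$. Lemma~\ref{lemma:airyupper}, equation \eqref{eq:Lstar}, and Lemma~\ref{lemma:potential}(3) therefore give
\begin{align}
\log|T(z)|&\le M(\zeta)-|\zeta|^{1/2}+C,\label{eq:Tupper}\\
\log|L_*(z)|&\ge M(\zeta)+\Lambda^{2/3}\max(-\re\zeta,0)/C-C\log^3n,\label{eq:Llower}
\end{align}
the latter at distance at least $h$ from the zeros of $P_*$.

Let $Q$ be the rectangle in the $z$-plane given by $-\sigma_0<\re\zeta<R$ and $|\im\zeta|<R'$. We choose $R'\in[R,R+1]$ so that $\partial Q$ is at distance at least $2h$ from the zeros of $P_*$, which is possible by their spacing. Within distance $h$ of $\partial Q$, the last two inequalities give $|T/L_*|\le\exp(-\Lambda^{1/20}/2)$. Here we use $\Lambda^{2/3}\sigma_0=\Lambda^{1/6}$ near the side $\re\zeta=-\sigma_0$, and $|\zeta|\ge R-1$ near the other three sides. For $z\notin\partial Q$, define
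\[
\cE(z)=\frac1{2\pi i}\oint_{\partial Q}\frac{T(w)}{L_*(w)(w-z)}\,dw.
\]
The contour has length $O(\kappa)$, and we can deform it within that neighborhood to stay at distance $h/2$ from $z$. Hence $|\cE(z)|\le\vartheta/2$ for all $z\notin\partial Q$, where $\vartheta=\exp(-\Lambda^{1/25})$.

Now let
\[
P_1(z)=P_*(z)\sum_w\frac{T(w)}{L_*'(w)(z-w)},
\]
where $w$ runs over the zeros of $P_*$ in $Q$. This is a real polynomial of degree less than $\deg P_*$. By the residue theorem, $P_1=T/\gamma-P_*\cE$ inside $Q$ and $P_1=-P_*\cE$ outside $Q$. The polynomial $P_2(z)=P_1(z)+sP_1(-z)$ therefore satisfies
\begin{equation}\label{eq:approx}
|\gamma P_2-\mathbf 1_QT|\le\vartheta|L_*|\qquad\text{for }x\ge0\text{ and }z\notin\partial Q.
\end{equation}
In particular, $\mu=-P_2(1)\ge\Lambda^{-1/4}/C$. The polynomial $P=P_2+\mu P_*$ is admissible; note that it is nonzero because $\deg P_2<\deg P_*$.

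We claim that the corresponding function $g$ is nonnegative for $t\ge t_0+\ell(a_1+\eta)$. Take $x$ and $I$ from Lemma~\ref{lemma:saddle}. Since $x$ determines $t$ and $g$ is continuous, we may ignore the at most two values of $t$ for which the line $\re z=x$ contains a side of $Q$. Inverting along this line and using \eqref{eq:approx} gives
\[
g(t)\ge\Bigl(\frac\mu2-\vartheta\Bigr)I+\frac N{2\pi}\int_\R\mathbf 1_Q(z)\,T(z)e^{-N(z-1)t}\,dy.
\]
If the line misses $Q$, the last term is zero. Otherwise the line is $\re\zeta=\sigma$ with $-\sigma_0<\sigma<R$, and without the factor $\mathbf 1_Q$ the last term would be $g_0(t)\ge0$. Since $\re(\zeta+2\sigma_0)^3\le\sigma^3+O(1)$ on the whole line, Lemma~\ref{lemma:airyupper} gives
\[
\int_{z\notin Q}|T(z)|\,dy\le C\delta e^{M(\sigma)}\int_R^\infty e^{-\sqrt\tau}\,d\tau.
\]
On the other hand, applying \eqref{eq:Llower} for $|y|\le\varepsilon/2$, where $M(\zeta)=M(\sigma)+O(1)$, gives
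\[
\int_\R|L_*(z)|\,dy\ge\varepsilon e^{M(\sigma)-C\log^3n}.
\]
As $\delta/\varepsilon\lesssim n$, the first integral is at most $\vartheta$ times the second. In both cases, therefore,
\[
g(t)\ge\Bigl(\frac\mu2-2\vartheta\Bigr)I>0.
\]
Since $\eta>0$ was arbitrary, this proves the upper bound and completes the proof of Theorem~\ref{theorem:main}. \qed

\medskip

Two limitations of Theorem~\ref{theorem:main} remain. The lower bound passes through a compactness argument, so we obtain no rate for the $o(1)$ term. Furthermore, neither term of the expansion depends on $s$ or on $n$ modulo $4$. Changing $n$ by a bounded amount changes the main term by $O(1/\kappa)$, and it would be interesting to know whether these parameters first appear at that order.

\begin{thebibliography}{ACHLT}

\bibitem[ACHLT]{ACHLT} N.~Afkhami-Jeddi, H.~Cohn, T.~Hartman, D.~de~Laat, and A.~Tajdini, \emph{High-dimensional sphere packing and the modular bootstrap}, J. High Energy Phys. \textbf{2020}, no.~12, Paper No.~066.

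\bibitem[BCK]{BCK10} J.~Bourgain, L.~Clozel, and J.-P.~Kahane, \emph{Principe d'Heisenberg et fonctions positives}, Ann. Inst. Fourier (Grenoble) \textbf{60} (2010), 1215--1232.

\bibitem[CDG]{CDG} H.~Cohn, D.~Dong, and F.~Gon\c{c}alves, \emph{Sign uncertainty principles and low-degree polynomials}, Proc. Amer. Math. Soc. Ser. B \textbf{11} (2024), 224--228.

\bibitem[CG]{CG19} H.~Cohn and F.~Gon\c{c}alves, \emph{An optimal uncertainty principle in twelve dimensions via modular forms}, Invent. Math. \textbf{217} (2019), 799--831.

\bibitem[DLMF]{DLMF} \emph{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov/}.

\bibitem[E]{Ed} R.~Edwin, \emph{Fourier inequalities and sign uncertainty II}, preprint, 2026, arXiv:2611.08224.

\bibitem[HMR]{HMR} T.~Hartman, D.~Maz\'a\v{c}, and L.~Rastelli, \emph{Sphere packing and quantum gravity}, J. High Energy Phys. \textbf{2019}, no.~12, Paper No.~048.

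\bibitem[LL]{LL} E.~Levin and D.~S.~Lubinsky, \emph{On the Airy reproducing kernel, sampling series, and quadrature formula}, Integral Equations Operator Theory \textbf{63} (2009), 427--438.

\bibitem[Ok]{Ok} A.~Okounkov, \emph{Generating functions for intersection numbers on moduli spaces of curves}, Int. Math. Res. Not. \textbf{2002}, no.~18, 933--957.

\bibitem[Op]{OAI} OpenAI, \emph{Ten advances in mathematics and theoretical computer science}, preprint, 2026.

\bibitem[ST]{ST} E.~B.~Saff and V.~Totik, \emph{Logarithmic potentials with external fields}, Grundlehren der mathematischen Wissenschaften, vol.~316, Springer-Verlag, Berlin, 1997.

\end{thebibliography}

\end{document}
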